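\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Mod}[1]{\, (\mathrm{mod}\, #1)}

\begin{document}

\title[Squarefree integers to very large moduli]{On squarefree integers in arithmetic progressions to very large moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost all moduli $q \leq x^{1-\varepsilon}$ we prove the expected asymptotic for the number of squarefree integers up to $x$, with a power saving, simultaneously in all reduced classes $a \Mod{q}$ with $|a| \leq q x^{-1/4-\varepsilon}$. At the top of the range this covers all residues up to nearly $q^{3/4}$. Among all reduced classes to moduli of a given size $Q \leq x^{1-\varepsilon}$, we show that the asymptotic fails for a proportion $O(x^{-7/8+\varepsilon})$. For smooth moduli we obtain square-root cancellation on average in the whole range, with no restriction on the integer $a$. The results are unconditional. Those of Prachar, Hooley, Nunes, Liu--Shparlinski--Zhang and Mangerel, which treat every class, stop at moduli of size about $x^{3/4}$.
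\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Sieving by the squares of small primes is easy in any long arithmetic progression. What makes squarefree numbers hard to count is the possibility that many terms are divisible by squares of primes larger than the length of the progression. For $(a,q) = 1$ put
$$
E(x;q,a) := \sum_{\substack{m \leq x \\ m \equiv a \Mod{q}}} \mu^2(m) - \frac{6}{\pi^2} \cdot \frac{x}{q} \prod_{p \mid q} \Big(1 - \frac{1}{p^2}\Big)^{-1}.
$$
A conjecture of Montgomery (see \cite{Croft}) predicts that $E(x;q,a) \ll_\varepsilon (x/q)^{1/4+\varepsilon}$ whenever $q \leq x^{1-\varepsilon}$. It would imply that, throughout this range,
\begin{equation} \label{eq:conj}
E(x;q,a) \ll x^{1-\delta}/q \quad \text{for some } \delta = \delta(\varepsilon) > 0.
\end{equation}

Prachar \cite{Prachar} proved \eqref{eq:conj} for $q \leq x^{2/3-\varepsilon}$. The exponent was raised to $25/36$ for squarefree $q$ by Nunes \cite{Nunes}, and to $196/261 = 0.7509\ldots$ for smooth squarefree $q$ by Mangerel \cite{Mangerel}. Hooley \cite{Hooley} reached $3/4$ for a positive proportion of moduli, and Liu, Shparlinski and Zhang \cite{LSZ} did so for almost all moduli. For larger $q$ one can average over $a$. Gorodetsky, Matom\"aki, Radziwi\l\l{} and Rodgers \cite{GMRR} found the mean square of $E(x;q,a)$ for prime $q \geq x^{5/11+\varepsilon}$, and it agrees with Montgomery's prediction. Their theorem is our starting point. When $q$ is close to $x$ it leaves room for $q^{1-o(1)}$ classes in which \eqref{eq:conj} fails, and these could lie anywhere.

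Our first result holds in the whole range of moduli in Montgomery's conjecture. It says that for most $q$ there is no exceptional class at all in a long interval of residues.

\begin{theorem} \label{thm:main}
Let $\varepsilon \in (0, \tfrac{1}{100})$ and put $A(q) = q x^{-1/4-\varepsilon}$. There exists $\delta = \delta(\varepsilon) > 0$ such that
\begin{equation} \label{eq:main}
\sum_{q \leq x^{1-\varepsilon}} \ \max_{\substack{|a| \leq A(q) \\ (a,q) = 1}} |E(x;q,a)| \ll_\varepsilon x^{1-\delta}.
\end{equation}
The same holds with $A(q) = q^{5/7-\varepsilon}$.
\end{theorem}

For example, for all but $O(Q^{1-\delta})$ moduli $q \in [Q,2Q)$, every reduced class with a representative $|a| \leq Q^{3/4-\varepsilon}$ contains asymptotically the expected number of squarefree integers up to $Q^{1+\varepsilon}$. Since the exceptional set is smaller by a power, this also holds for almost all prime moduli.

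For a single fixed $a$ the estimate \eqref{eq:main} is elementary, and its content lies in the maximum. Treating the residues one at a time leads to counting $q$ for which several numbers $a + hq$ are squarefree. Reuss \cite{Reuss} obtained the error exponent $3/5$ in this problem, so that even a uniform version of his theorem would allow only about $q^{2/5}$ residues. We let $a$ and $q$ vary together.

When all residues are admitted we can still show that exceptional classes are very rare. The saving is a fixed power of $x$, however short the progressions are.

\begin{theorem} \label{thm:main2}
Let $\varepsilon \in (0, \tfrac{1}{100})$. There exists $\delta = \delta(\varepsilon) > 0$ such that, for $1 \leq Q \leq x^{1-\varepsilon}$,
$$
\#\Big\{ (q,a) \colon Q \leq q < 2Q, \ 1 \leq a \leq q, \ (a,q) = 1, \ |E(x;q,a)| > \frac{x^{1-\delta}}{Q} \Big\} \ll_\varepsilon Q^2 x^{-7/8+\varepsilon}.
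$$
\end{theorem}

Thus a typical modulus has $O(x^{1/8})$ exceptional classes, and a typical modulus below $x^{7/8-\varepsilon}$ has none. Indeed Theorem \ref{thm:main2} with $\varepsilon/2$ in place of $\varepsilon$, together with the trivial bound $E(x;q,a) \ll x/q$, gives
\begin{equation} \label{eq:level}
\sum_{q \leq x^{7/8-\varepsilon}} \max_{(a,q) = 1} |E(x;q,a)| \ll_\varepsilon x^{1-\delta}
\end{equation}
for some $\delta = \delta(\varepsilon) > 0$.

For smooth moduli we can drop the restriction on the size of $a$, provided that one integer $a$ serves for all moduli. By the Chinese remainder theorem this amounts to prescribing the class freely at each prime, as in the work of Zhang \cite{Zhang} and Polymath \cite{Polymath} on primes.

\begin{theorem} \label{thm:smooth}
Let $\varepsilon \in (0, \tfrac{1}{100})$ and $1 \leq Q \leq x$. Let $\mathcal{Q}$ be the set of integers $q \in [Q,2Q)$ with no prime factor exceeding $x^{\varepsilon}$. Then, uniformly in $a \in \mathbb{Z}$,
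$$
\frac{1}{Q} \sum_{\substack{q \in \mathcal{Q} \\ (q,a) = 1}} |E(x;q,a)|^2 \ll_\varepsilon x^{3\varepsilon} \cdot \frac{x}{Q}.
$$
\end{theorem}

These results fall short of Montgomery's conjecture. They require an average over $q$, and they do not reach the exponent $1/4$. We have also not been able to prove \eqref{eq:main} with the maximum over all reduced classes, which would be the Elliott--Halberstam conjecture for squarefree numbers.

\subsection{Progressions in many directions}
The following informal remark, which is not used later, suggests why this last problem is hard. Suppose that most $q$ of size $Q$ had an exceptional class. Then the sparse set of integers up to $x$ with a large square factor would contain a substantial part of a progression of length $x/Q$ with almost every difference. The arithmetic Kakeya conjecture (see \cite{GreenRuzsa}) predicts that very sparse sets cannot contain long progressions with so many differences. Our arguments replace that conjecture by the special structure of the multiples of squares.

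\subsection{Conventions and Notations}
We write $n \sim N$ for $N \leq n < 2N$. The letters $p$ and $\varpi$ denote primes, and a maximum over the empty set is $0$. Implied constants may depend on $\varepsilon$ and on a small parameter $\eta$, and $x$ is taken to be large in terms of both.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:main2}}

Both theorems rest on two propositions, whose proofs occupy Sections \ref{se:small}--\ref{se:det}. Given $\varepsilon$ and $1 \leq Q \leq x^{1-\varepsilon}$, we set
$$
L := \lfloor 2/\varepsilon \rfloor + 1, \qquad \delta := \frac{\varepsilon}{20L}, \qquad H := \frac{x}{Q} \geq x^{\varepsilon}.
$$
Let $\mathcal{S}_D$ be the set of positive integers $m \leq x$ that are divisible by the square of a prime $p \sim D$. We call a pair $(q,a)$ with $q \sim Q$ and $(a,q) = 1$ \emph{$D$-exceptional} if at least $H x^{-2\delta}$ elements of $\mathcal{S}_D$ are congruent to $a \Mod{q}$.

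\begin{proposition} \label{pr:small}
Suppose that $q \sim Q$, $(a,q) = 1$ and $|E(x;q,a)| > H x^{-\delta}$. Then $(q,a)$ is $D$-exceptional for some power of two $D \in [\sqrt{H}, \sqrt{x}]$.
\end{proposition}

\begin{proposition} \label{pr:large}
Let $\eta > 0$ and $x^{\varepsilon/2} \leq D \leq x^{1/2}$. Let $S, T \geq 1$ satisfy $ST \leq x^2$, and let $h_1, \dots, h_L$ be non-negative integers with $S + h_i T \leq 5x$. Consider the coprime pairs $(s,t)$ with $|s| \leq S$ and $|t| \leq T$ for which there are distinct primes $p_1, \dots, p_L \sim D$ such that
$$
s + h_i t \neq 0 \quad \text{and} \quad p_i^2 \mid s + h_i t \qquad (1 \leq i \leq L).
$$
The number of such pairs is $\ll (ST)^{1/2} x^{1/8+\eta}$.
\end{proposition}

Proposition \ref{pr:small} is routine. Proposition \ref{pr:large} begins with lattices of the kind used by Greaves \cite{Greaves} for squarefree values of binary forms, and then applies a determinant method inside each lattice.

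In the first deduction we average over short subprogressions, in the manner of Varnavides \cite{Varnavides}. In this way one exceptional class produces nearly $H^2$ pairs $(s,t)$.

\begin{proof}[Proof of Theorem \ref{thm:main2} assuming Propositions \ref{pr:small} and \ref{pr:large}]
Fix $D \in [\sqrt{H}, \sqrt{x}]$, and let $N$ be the number of $D$-exceptional pairs $(q,a)$ with $1 \leq a \leq q$. By Proposition \ref{pr:small} it is enough to show that $N \ll Q^2 x^{-7/8+\varepsilon/2}$. Put $J = \lceil x^{3\delta} \rceil$ and $R = H/(2J)$.

Take such a pair and a prime $r \in (R/2, R]$. Say that an integer $h \in [0,H)$ is marked if $a + hq \in \mathcal{S}_D$ and $r \nmid a + hq$. Since $(a,q) = 1$, the second condition removes at most $H/r + 1 \leq 4J + 1$ values of $h$. So at least $Hx^{-2\delta} - 4J - 1$ values are marked.

Cut each residue class modulo $r$ in $[0,H)$ into blocks of $J$ consecutive elements, the last of which may be shorter. There are at most $H/J + 2r \leq 2H/J$ blocks in all. Those with fewer than $L$ marked elements contain at most $2LHx^{-3\delta}$ marked elements between them. Hence at least $Hx^{-2\delta}/(2J)$ blocks have $L$ or more marked elements.

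The first $L$ marked elements of such a block give terms of the progression of the form
$$
s + h_i t \in \mathcal{S}_D, \qquad t = rq \leq x/J, \qquad 0 = h_1 < h_2 < \dots < h_L < J.
$$
Here $(s,t) = 1$, because $s \equiv a \Mod{q}$ and $r \nmid s$. Choose $p_i \sim D$ with $p_i^2 \mid s + h_i t$. These primes do not divide $t$ and they exceed $J$, so they are distinct.

The triple $(s,t,r)$ determines $q$, $a$ and the block. Moreover $r$ is a prime factor of $t$ larger than $x^{\varepsilon/2}$, so it has $O(1)$ possible values once $t$ is given. There are $\gg R/\log x$ primes $r$ and at most $J^L$ tuples $(h_i)$. Proposition \ref{pr:large} with $S = x$, $T = x/J$ and $\eta = \delta$ therefore gives
$$
N \cdot \frac{R}{\log x} \cdot \frac{Hx^{-2\delta}}{J} \ll J^L x^{9/8+\delta}.
$$
Thus $N \ll H^{-2} x^{9/8 + (3L+10)\delta} \ll Q^2 x^{-7/8+\varepsilon/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Propositions \ref{pr:small} and \ref{pr:large}]
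First let $A(q) = q x^{-1/4-\varepsilon}$. The identity $\mu^2(m) = \sum_{d^2 \mid m} \mu(d)$ gives $E(x;q,a) \ll \sqrt{x}$, so the moduli $q \leq x^{1/3}$ contribute $O(x^{5/6})$.

Let $x^{1/3} \leq Q \leq x^{1-\varepsilon}$, and put $S = 2Qx^{-1/4-\varepsilon}$ and $T = 2Q$. Fix $D \in [\sqrt{H}, \sqrt{x}]$, and let $N$ be the number of $D$-exceptional pairs $(q,a)$ with $|a| \leq S$. For such a pair there are at least $Hx^{-2\delta}$ integers $h \in [0,2H]$ with $a + hq \in \mathcal{S}_D$. Attach to each of them a prime $p \sim D$ whose square divides $a + hq$. As $p \nmid q$ and $p^2 \geq H$, no prime is attached to more than three values of $h$. We thus obtain $\gg (Hx^{-2\delta})^L$ tuples $(h_1, \dots, h_L)$ whose primes are distinct.

There are $O(H^L)$ tuples in all, and to each we apply Proposition \ref{pr:large} with $(s,t) = (a,q)$ and $\eta = \delta$. This yields
$$
N \ll x^{2L\delta} (ST)^{1/2} x^{1/8+\delta} \ll Q x^{-\varepsilon/4}.
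$$
By Proposition \ref{pr:small} and the trivial bound $E(x;q,a) \ll H$, the moduli $q \sim Q$ contribute to \eqref{eq:main} at most
$$
Q \cdot Hx^{-\delta} + Q x^{-\varepsilon/4} (\log x) \cdot H \ll x^{1-\delta},
$$
up to a constant. Summing over dyadic $Q$ proves \eqref{eq:main}, with $\delta/2$ in place of $\delta$.

Now let $A(q) = q^{5/7-\varepsilon}$. The moduli $q \leq x^{7/8-\varepsilon/2}$ are covered by \eqref{eq:level}. For larger $q$ we have $q^{5/7-\varepsilon} \leq q x^{-1/4-\varepsilon/4}$, so they are covered by the first part with $\varepsilon/4$ in place of $\varepsilon$.
\end{proof}

The only obstacle to admitting all residues in Theorem \ref{thm:main} is the factor $x^{1/8}$ in Proposition \ref{pr:large}. Without it the proof of Theorem \ref{thm:main2} would leave only $O(Q x^{\varepsilon/2}/H)$ exceptional pairs for each $D$. As Section \ref{se:large} shows, there is no such factor when $(ST)^{1/2}$ is an integral power of $D$. The loss comes from the values of $D$ in between, where we would like to impose a fractional number of the conditions $p_i^2 \mid s + h_i t$.

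\section{Lemmas}

\subsection{Lattice points in a box}

\begin{lemma} \label{le:lattice}
Let $\Lambda \subset \mathbb{Z}^2$ be a lattice of index $\Delta$, and let $\mathcal{B} = [-S,S] \times [-T,T]$. There are a basis $b_1, b_2$ of $\Lambda$ and numbers $Y_1 \geq Y_2 > 0$ such that
$$
Y_1 Y_2 \leq 4ST/\Delta, \qquad Y_1 b_1 \in 2\mathcal{B}, \qquad Y_2 b_2 \in 2\mathcal{B},
$$
and every point $Ub_1 + Vb_2$ of $\Lambda \cap \mathcal{B}$ has $|U| \leq Y_1$ and $|V| \leq Y_2$. The number of coprime pairs in $\Lambda \cap \mathcal{B}$ is $\ll 1 + ST/\Delta$, and it is at most $2$ if $Y_2 < 1$.
\end{lemma}

\begin{proof}
Use the Euclidean norm given by $\|(s,t)\|^2 = (s/S)^2 + (t/T)^2$. Take a reduced basis, so that $\|b_1\| \leq \|b_2\|$ and $|\langle b_1, b_2 \rangle| \leq \|b_1\|^2/2$. Then
$$
\|Ub_1 + Vb_2\|^2 \geq \tfrac12 \big( U^2 \|b_1\|^2 + V^2 \|b_2\|^2 \big) \quad \text{and} \quad \|b_1\| \cdot \|b_2\| \geq \frac{\Delta}{ST}.
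$$
So $Y_i = 2/\|b_i\|$ have the stated properties. If $Ub_1 + Vb_2$ is a coprime pair then $(U,V) = 1$. When $Y_2 < 1$ this forces $V = 0$ and $U = \pm 1$. Otherwise there are $O(Y_1 Y_2)$ choices for $U$ and $V$.
\end{proof}

\subsection{Integer points on curves}

\begin{lemma} \label{le:BHB}
Let $F \in \mathbb{Z}[X_1,X_2]$ be irreducible over $\mathbb{Q}$, and let $B_1, B_2 \geq 2$ and $\eta > 0$. Let $B$ be the maximum of $B_1^{e_1} B_2^{e_2}$ over the monomials $X_1^{e_1} X_2^{e_2}$ occurring in $F$. The number of integer zeros of $F$ with $|X_1| \leq B_1$ and $|X_2| \leq B_2$ is
$$
\ll (B_1 B_2)^{\eta} \exp\Big( \frac{\log B_1 \log B_2}{\log B} \Big),
$$
with an implied constant depending only on $\eta$ and the degree of $F$.
\end{lemma}

\begin{proof}
This is due to Browning and Heath-Brown \cite[Theorem 1]{BHB}. See \cite[Lemma 6]{CD} for this formulation.
\end{proof}

\section{The range $p < \sqrt{H}$: Proof of Proposition \ref{pr:small}}
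\label{se:small}

Let $z$ be the power of two in $[\sqrt{H}, 2\sqrt{H})$. Since $(a,q) = 1$,
$$
\sum_{\substack{m \leq x \\ m \equiv a \Mod{q}}} \ \sum_{\substack{d^2 \mid m \\ d < z}} \mu(d) = \sum_{\substack{d < z \\ (d,q) = 1}} \mu(d) \Big( \frac{x}{qd^2} + O(1) \Big) = \frac{6}{\pi^2} \cdot \frac{x}{q} \prod_{p \mid q} \Big(1 - \frac{1}{p^2}\Big)^{-1} + O(\sqrt{H}).
$$
The inner sum on the left is always $O(x^{\delta/2})$, and it equals $\mu^2(m)$ unless $d^2 \mid m$ for some $d \geq z$.

If such a $d$ has no prime factor $p \geq z$, then it has a divisor $e \in [\sqrt{z}, z)$. Indeed, either one of its prime factors lies in this interval, or we may multiply prime factors together until the product first reaches $\sqrt{z}$. The number of terms of the progression divisible by the square of such an $e$ is at most
$$
\sum_{\sqrt{z} \leq e < z} \Big( \frac{H}{e^2} + 1 \Big) \ll H^{3/4}.
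$$
Consequently
$$
E(x;q,a) \ll x^{\delta/2} \Big( H^{3/4} + \sum_{D} \#\{ m \in \mathcal{S}_D \colon m \equiv a \Mod{q} \} \Big),
$$
where $D$ runs over the powers of two in $[z, \sqrt{x}]$. If $(q,a)$ is not $D$-exceptional for any of them, the right-hand side is $O(Hx^{-3\delta/2} \log x)$. This contradicts the hypothesis.

\section{The range $p \geq \sqrt{H}$: Proof of Proposition \ref{pr:large}}
\label{se:large}

We shall need the following estimate for a single linear form, which is proved in the next section.

\begin{proposition} \label{pr:det}
Let $\eta > 0$, $\tfrac14 \leq u \leq \tfrac12$ and $\tfrac18 \leq y \leq \tfrac12$. Let $Y_1 \geq Y_2 \geq 1$ satisfy $Y_1 Y_2 \leq 4x^{2y}$, and let $\ell(U,V) = c_1 U + c_2 V$ be an integral linear form with $|c_1| Y_1 + |c_2| Y_2 \leq 20x$. Let $\mathcal{P}$ be the set of primes $p \sim x^u$ for which there are coprime integers $U, V$ with
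\begin{equation} \label{eq:points}
|U| \leq Y_1, \qquad |V| \leq Y_2, \qquad \ell(U,V) \neq 0, \qquad p^2 \mid \ell(U,V).
\end{equation}
Then $|\mathcal{P}| \ll x^{y + 1/8 + \eta}$.
\end{proposition}

In the setting of Proposition \ref{pr:large}, write
$$
D = x^u, \qquad ST = x^{2\sigma}, \qquad j = \lfloor \sigma/u \rfloor, \qquad y = \sigma - ju \in [0,u).
$$
Since $\sigma \leq 1$ and $u \geq \varepsilon/2$, we have $j + 1 \leq L$. For distinct primes $p_1, \dots, p_i \sim D$ the first $i$ divisibility conditions define a lattice of index $(p_1 \cdots p_i)^2 \geq D^{2i}$. By Lemma \ref{le:lattice} this lattice contains $O(x^{2y})$ of our pairs when $i = j$, and $O(1)$ of them when $i = j + 1$. Summing over the primes, we see that the number of pairs is
$$
\ll \min\{ D^j x^{2y}, D^{j+1} \} = x^{\sigma + \min\{y, u-y\}}.
$$
We may therefore assume that $y > 1/8$ and $u - y > 1/8$. In particular $u > 1/4$.

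Fix $p_1, \dots, p_j$, and apply Lemma \ref{le:lattice} to the corresponding lattice. If $Y_2 < 1$ it contains at most two of our pairs. Otherwise write $(s,t) = Ub_1 + Vb_2$ and $s + h_{j+1} t = \ell(U,V)$. Then $U$ and $V$ are coprime, $Y_1 Y_2 \leq 4x^{2y}$, and
$$
|c_1| Y_1 + |c_2| Y_2 \leq 4(S + h_{j+1} T) \leq 20x.
$$
By Proposition \ref{pr:det} there are $O(x^{y+1/8+\eta})$ possibilities for $p_{j+1}$, and we have seen that each accounts for $O(1)$ pairs. The total is $\ll D^j x^{y+1/8+\eta} = x^{\sigma + 1/8 + \eta}$, as required.

\section{The determinant method: Proof of Proposition \ref{pr:det}}
\label{se:det}

Put $D = x^u$ and $\kappa = y + 1/8$. We may suppose that $\eta < 1/10$, and since $\eta$ is arbitrary it suffices to show that $|\mathcal{P}| \ll x^{\kappa + 3\eta}$. For each $p \in \mathcal{P}$ choose one coprime solution of \eqref{eq:points}, and let $\mathcal{Z}$ be the set of the resulting triples $(U,V,p)$. Distinct points of $\mathcal{Z}$ have distinct last coordinates. We may assume that $\mathcal{Z}$ is non-empty, so that $\ell$ is not the zero form.

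Call a non-zero polynomial $G \in \mathbb{Z}[U,V,d]$ \emph{admissible} if it is homogeneous in $U, V$, its degree is $O(1)$, and its coefficients are at most $x^{O(1)}$ in absolute value. By Gelfond's inequality the irreducible factors of an admissible polynomial are admissible.

The proof has three steps. We first show that the points of $\mathcal{Z}$ with $p$ in a given class to a modulus slightly larger than $x^\kappa$ lie on one curve. For this we use Heath-Brown's $p$-adic version \cite{HB02} of the method of Bombieri and Pila \cite{BP}; determinant methods were applied to large square factors in \cite{HB12} and \cite{Reuss}. We then bound the number of points on any one curve. Finally we compare the curves obtained from different moduli, changing one prime at a time as in Salberger's work \cite{Salberger}.

\subsection{Auxiliary curves}

\begin{lemma} \label{le:aux}
Let $w \geq x^{\kappa+\eta}$ be a squarefree integer whose prime factors are less than $D$, and let $c \in \mathbb{Z}$. There is an admissible polynomial vanishing at all $(U,V,p) \in \mathcal{Z}$ with $p \equiv c \Mod{w}$.
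\end{lemma}

\begin{proof}
Let $k = \lceil 2/\eta \rceil$ and $n = \ell(U,V)/d^2$. On $\mathcal{Z}$ the function $n$ takes integer values of size $O(x^{1-2u})$. Consider the monomials
\begin{equation} \label{eq:monomials}
\begin{aligned}
& d^{\,b} U^i V^{k-i} && (0 \leq b < k, \ \ 0 \leq i \leq k), \\
& n^f d^{\,b} U^i V^{k-f-i} && (1 \leq f \leq k, \ \ b \in \{0,1\}, \ \ 0 \leq i \leq k-f).
\end{aligned}
\end{equation}
Each line has $k(k+1)$ members, so there are $M = 2k(k+1)$ in all. Every monomial is a power $d^{\gamma}$, with $\gamma \in \mathbb{Z}$, times an integral form of degree $k$ in $U, V$. The exponent is $\gamma = b \geq 0$ in the first line, and $\gamma = b - 2f < 0$ in the second, where it determines $b$ and $f$. It follows that the monomials are linearly independent.

Let $\Delta$ be the determinant of their values at $M$ points $(U_j, V_j, p_j) \in \mathcal{Z}$ with $p_j \equiv c \Mod{w}$. We claim that $\Delta = 0$.

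Take a prime $\varpi \mid w$ and write $p_j = c + \varpi \tau_j$. As $\varpi < D$, the number $c$ is a unit in $\mathbb{Z}_{\varpi}$, and
$$
p_j^{\gamma} = \sum_{\lambda \geq 0} \binom{\gamma}{\lambda} c^{\gamma - \lambda} \varpi^{\lambda} \tau_j^{\lambda}.
$$
So each column of the matrix is a convergent $\mathbb{Z}_\varpi$-linear combination of the vectors
$$
\varpi^{\lambda} \big( \tau_j^{\lambda} U_j^i V_j^{k-i} \big)_{j \leq M} \qquad (\lambda \geq 0, \ \ 0 \leq i \leq k).
$$
When we expand $\Delta$ by multilinearity, a non-zero term must involve $M$ distinct pairs $(\lambda, i)$. The sum of their first entries is at least $(k+1)(0 + 1 + \dots + (2k-1))$. This holds for every $\varpi \mid w$, whence
\begin{equation} \label{eq:divides}
w^{k(k+1)(2k-1)} \mid \Delta.
\end{equation}

We next bound $\Delta$ from above. The product of all the monomials \eqref{eq:monomials} has degree $k^2(k+1)/2$ in $d$, and degree
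$$
\Sigma := 2 \sum_{f=1}^{k} f(k-f+1) = \frac{k(k+1)(k+2)}{3}
$$
in $n$. By symmetry its degree in each of $U$ and $V$ is $(kM - \Sigma)/2$. Since $Y_1 Y_2 \ll x^{2y}$, we obtain $\Delta \ll x^{k(k+1)\xi}$ with
\begin{align*}
\xi &= 2ky + \frac{(k+2)(1 - 2u - y)}{3} + \frac{ku}{2} \\
&= 2k \Big( y + \frac{2 - u - 2y}{12} \Big) + \frac{2(1 - 2u - y)}{3} \leq 2k\kappa + 1.
\end{align*}
In the last step we used $u + 2y \geq 1/2$. On the other hand $(2k-1)(\kappa + \eta) \geq 2k\kappa + 3$, because $k\eta \geq 2$ and $\kappa + \eta \leq 1$. Comparing with \eqref{eq:divides}, we see that $\Delta = 0$.

Thus the matrix of values of the monomials at all the points in question has rank less than $M$. Its entries are integers of size $x^{O(1)}$. By Cramer's rule some non-trivial combination of the monomials, with integer coefficients of size $x^{O(1)}$, vanishes at all these points. Multiplying it by $d^{2k}$ gives an admissible polynomial.
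\end{proof}

\subsection{Points on a single curve}

\begin{lemma} \label{le:curve}
An admissible polynomial $G$ that is irreducible over $\mathbb{Q}$ vanishes at $O(x^{\kappa + \eta/2})$ points of $\mathcal{Z}$.
\end{lemma}

\begin{proof}
Let $e$ be the degree of $G$ in $U, V$. If $e = 0$ there are $O(1)$ possible values of $p$.

Suppose that $e \geq 2$. Then $G(X,1,d)$ is irreducible of degree $e$ in $X$. Let $g(d)$ be its leading coefficient. The polynomial
$$
F(W,d) = g(d)^{e-1} G(W/g(d), 1, d) \in \mathbb{Z}[W,d]
$$
is monic of degree $e$ in $W$, and it is irreducible. There are $O(1)$ points with $g(p) = 0$. There are also $O(1)$ points with $V = 0$, since for these $p^2 \mid c_1$ and $c_1 \neq 0$. At any other point of $\mathcal{Z}$ on $G = 0$, the number $W = g(p)U/V$ is a rational root of $F(W,p)$, and hence an integer. It satisfies $|W| \leq B_1$ for some $B_1 = x^{O(1)}$. Lemma \ref{le:BHB} applies with $B_2 = 2D$ and $B \geq B_1^2$, and gives $O(D^{1/2} x^{\eta/2})$ points. This is acceptable, as $u/2 \leq 1/4 \leq \kappa$.

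Finally suppose that $e = 1$, so that $G = \alpha(d) V - \beta(d) U$ with $\alpha, \beta \in \mathbb{Z}[d]$ coprime over $\mathbb{Q}$. The ideal generated by $\alpha$ and $\beta$ in $\mathbb{Z}[d]$ contains a non-zero integer $\rho$ of size $x^{O(1)}$. Since $(U,V) = 1$, each point on $G = 0$ satisfies
$$
\alpha(p) = gU, \qquad \beta(p) = gV
$$
for some integer $g \mid \rho$. There are $O(x^{\eta/4})$ choices for $g$. We fix one and distinguish three cases.

If $\beta$ is not constant, each value of $V$ gives $O(1)$ values of $p$. There are then $O(Y_2) = O(x^y)$ points.

If $\beta$ is constant and $\deg \alpha \geq 2$, we apply Lemma \ref{le:BHB} to $gU - \alpha(d)$, with $B_1 = 2Y_1$, $B_2 = 2D$ and $B \geq B_2^2$. This gives $O(Y_1^{1/2} x^{\eta/4}) = O(x^{y + \eta/4})$ points.

If $\beta$ is constant and $\deg \alpha \leq 1$, write $c_1 \alpha(d) + c_2 \beta(d) = e_0 + e_1 d$. Then $e_0 + e_1 p = g\,\ell(U,V)$ is a non-zero multiple of $p^2$. So either $e_0 \neq 0$ and $p \mid e_0$, or $e_0 = 0$, $e_1 \neq 0$ and $p \mid e_1$. As $e_0$ and $e_1$ have size $x^{O(1)}$, there are $O(1)$ points.
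\end{proof}

\subsection{Varying the modulus}

Multiplying the bound of Lemma \ref{le:curve} by the number of classes would be useless. What we use is that a curve has fewer points than there are available moduli. This lets us choose a modulus that separates most points from all others on their curve.

Put $P = x^{\eta}$ and $\nu = \lceil \kappa/\eta \rceil + 1$, so that
$$
x^{\kappa + \eta} \leq P^{\nu} \leq x^{\kappa + 2\eta}.
$$
For every product $w$ of $\nu$ distinct primes $\varpi \sim P$ and every class $c \Mod{w}$, fix a polynomial $G_{w,c}$ as in Lemma \ref{le:aux}. For $z = (U,V,p) \in \mathcal{Z}$ choose an irreducible factor $\Gamma(w,z)$ of $G_{w,p}$ that vanishes at $z$. We identify polynomials that are proportional.

Given distinct primes $\varpi_1, \dots, \varpi_{2\nu} \sim P$, set
$$
w_i = \varpi_{i+1} \varpi_{i+2} \cdots \varpi_{i+\nu} \qquad (0 \leq i \leq \nu).
$$
Every $z = (U,V,p) \in \mathcal{Z}$ has at least one of the following properties.
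\begin{enumerate}
\item[(i)] $\Gamma(w_i, z) \neq \Gamma(w_{i+1}, z)$ for some $0 \leq i < \nu$.
\item[(ii)] $\Gamma(w_\nu, z)$ vanishes at no other point $(U',V',p') \in \mathcal{Z}$ with $p' \equiv p \Mod{w_\nu}$.
\item[(iii)] $\Gamma(w_0, z)$ vanishes at some other point $(U',V',p') \in \mathcal{Z}$ with $p' \equiv p \Mod{w_\nu}$.
\end{enumerate}
Indeed, if (i) fails then $\Gamma(w_0,z) = \Gamma(w_\nu,z)$, and so one of (ii) and (iii) holds.

To count the points with property (i), fix $i$ and the class of $p$ modulo the least common multiple of $w_i$ and $w_{i+1}$, which is $O(P^{\nu+1})$. This fixes $G_{w_i,p}$ and $G_{w_{i+1},p}$, each of which has $O(1)$ irreducible factors. By B\'ezout's theorem, two distinct irreducible factors have $O(1)$ common zeros in $\mathbb{P}^1 \times \mathbb{A}^1$. Hence $O(P^{\nu+1})$ points have property (i).

For each class $c \Mod{w_\nu}$ and each irreducible factor $\Gamma$ of $G_{w_\nu,c}$, at most one point in that class has $\Gamma(w_\nu,z) = \Gamma$ and property (ii). Hence $O(P^{\nu})$ points have property (ii).

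These two bounds hold for any choice of the primes. Now fix $\varpi_1, \dots, \varpi_\nu$, which fixes every $\Gamma(w_0,z)$. Choose $(\varpi_{\nu+1}, \dots, \varpi_{2\nu})$ uniformly at random among the $\gg (P/\log x)^{\nu}$ remaining possibilities. For a given $z$, Lemma \ref{le:curve} shows that $\Gamma(w_0,z)$ vanishes at $O(x^{\kappa+\eta/2})$ other points of $\mathcal{Z}$. For each of these, the non-zero integer $p' - p$ has $O(1)$ prime factors $\varpi \sim P$, so that $w_\nu \mid p' - p$ for only $O(1)$ choices. The probability that $z$ has property (iii) is therefore
$$
\ll x^{\kappa + \eta/2} P^{-\nu} (\log x)^{\nu} \leq x^{-\eta/2} (\log x)^{\nu}.
$$
For large $x$ there is thus a choice of primes for which at most half of the points have property (iii). With this choice
$$
|\mathcal{P}| = |\mathcal{Z}| \ll P^{\nu+1} \leq x^{\kappa + 3\eta},
$$
and Proposition \ref{pr:det} follows.

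\section{Smooth moduli: Proof of Theorem \ref{thm:smooth}}

As in \cite{Hooley} and \cite{Mangerel}, we pass to a divisor of $q$ of convenient size. We then average over the complementary divisor.

Let $H = x/Q$. For $(v,a) = 1$, let $\mathcal{A}_D(v)$ be the set of positive integers $m \leq x$ with $m \equiv a \Mod{v}$ that are divisible by $d^2$ for some integer $d \sim D$. We split the sum $\mu^2(m) = \sum_{d^2 \mid m} \mu(d)$ at $d = \sqrt{H}$. Treating the small $d$ as in Section \ref{se:small} and using the divisor bound for the others, we find that
\begin{equation} \label{eq:split}
E(x;q,a) \ll \sqrt{H} + x^{\varepsilon/4} \sum_{D} |\mathcal{A}_D(q)|,
\end{equation}
where $D$ runs over the numbers $2^i \sqrt{H} \leq \sqrt{x}$ with $i \geq 0$.

Fix $D$ and put $R = D^2/H$, so that $1 \leq R \leq Q$. By multiplying its prime factors together one at a time, we can write each $q \in \mathcal{Q}$ as $q = vr$ with $R \leq r \leq Rx^{\varepsilon}$. Then $Qx^{-\varepsilon}/R \leq v < 2Q/R$. If $(v,a) = 1$, only integers $d$ coprime to $v$ contribute to $\mathcal{A}_D(v)$, and so
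$$
|\mathcal{A}_D(v)| \leq \sum_{d \sim D} \Big( \frac{x}{vd^2} + 1 \Big) \ll Dx^{\varepsilon}.
$$
Two distinct elements $m, m'$ of $\mathcal{A}_D(vr)$ lie in $\mathcal{A}_D(v)$ and satisfy $r \mid m - m'$. Given $m$ and $m'$, there are $O(x^{\varepsilon/4})$ such $r$. Therefore
$$
\sum_{\substack{q \in \mathcal{Q} \\ (q,a) = 1}} |\mathcal{A}_D(q)| \big( |\mathcal{A}_D(q)| - 1 \big) \ll \frac{Q}{R} \cdot (Dx^{\varepsilon})^2 \cdot x^{\varepsilon/4} = x^{1 + 9\varepsilon/4}.
$$
Since $N^2 \leq 2N(N-1) + 1$, the sum of $|\mathcal{A}_D(q)|^2$ obeys the same bound. Squaring \eqref{eq:split} and applying Cauchy--Schwarz to the sum over $D$, we conclude that
$$
\sum_{\substack{q \in \mathcal{Q} \\ (q,a) = 1}} |E(x;q,a)|^2 \ll QH + x^{\varepsilon/2} (\log x)^2 \cdot x^{1 + 9\varepsilon/4} \ll x^{1 + 3\varepsilon}.
$$
This proves Theorem \ref{thm:smooth}.

\end{document}
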